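\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Assu}[Thm]{Assumption}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\SSS}{\mathbb S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\h}{\mathrm H}
\newcommand{\Db}{\mathcal D^{\mathrm b}}
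\newcommand{\GL}{\widetilde{\mathrm{GL}}{}^{+}_{2}(\mathbb R)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\Stab}{\mathsf{Stab}}
\DeclareMathOperator{\Ku}{\mathsf{Ku}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Stability manifolds of Kuznetsov components]{Stability manifolds and torsion pairs\\ in Kuznetsov components of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the stability manifold of the Kuznetsov component of $X$ is a single $\GL$-orbit, and hence connected and contractible, when $X$ is a cubic threefold, a quartic double solid, a Veronese double cone, a Gushel--Mukai threefold or a cubic fivefold. We also prove that these categories have no non-trivial semiorthogonal decompositions, and we obtain both results for del Pezzo surfaces of Picard rank one and degree at most three over any field. The proofs rest on a description of all torsion pairs: each non-trivial one is a bounded $t$-structure whose heart lies between a standard $t$-structure and its twist by the Serre functor.
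\end{abstract}

\maketitle

\section{Introduction}

Bridgeland \cite{Br} associated with a triangulated category $\T$ a complex manifold $\Stab\T$, whose points are bounded $t$-structures together with compatible central charges. The whole manifold has been determined for curves \cite{Ma} and for generic K3 categories \cite{HMS}, and components of finite type are contractible \cite{QW}. It was long expected that $\Stab\T$ is always contractible, but even connectedness can fail (see the introduction of \cite{K3}). Connectedness is hard to decide in a given example, since a deformation argument never leaves the component in which it starts.

Over the last decade much attention has been given to Kuznetsov components of Fano varieties (see \cite{BLMS,BMMS,FP,JLLZ,LLPZ,PR,PY}). Many of them are fractionally Calabi--Yau and carry stability conditions that are compatible with the Serre functor. These \emph{Serre-invariant} stability conditions (Definition \ref{Def:inv}) are a main tool for moduli spaces and categorical Torelli theorems. As far as we know, it has remained open whether there are any others, even for a cubic threefold.

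The purpose of this paper is to show that there are no others when the numerical Grothendieck group is negative definite of rank two and the Calabi--Yau dimension is less than three. We deduce this from a description of all torsion pairs (Definition \ref{Def:torsion}), which also shows that these categories are semiorthogonally indecomposable. This description resembles a result of Iyama and Jin \cite{IJ}, who locate hearts between one $t$-structure and the Serre twist of another.

\subsection{Stability conditions on Kuznetsov components}\label{section:1.1}
Let $X$ be one of the smooth complex Fano varieties in Figure \ref{figure}. Its \emph{Kuznetsov component} $\Ku(X)\subset\Db(X)$ is the right orthogonal of a standard exceptional collection. This collection is $(\OO,\OO(1))$ for the threefolds of index two, it is $(\mathcal E,\OO)$ with $\mathcal E$ the Mukai bundle for those of index one, and it is $(\OO,\dots,\OO(3))$ for the cubic fivefold. We write $\SSS$ for the Serre functor of $\Ku(X)$, and $\chi$ for the Euler form on its numerical Grothendieck group, which has rank two. All stability conditions in this paper are numerical and have the support property (Definition \ref{Def:stab}). The upper half-plane is denoted by $\HH$.

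\begin{figure}[ht]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l||c|c|c|}
\hline
$X$ & Serre functor & $-\chi(v,v)$ & $c$\\
\hline\hline
cubic threefold & $\SSS^3\cong[5]$ & $x^2+xy+y^2$ & $1/3$\\ \hline
prime Fano threefold of genus $8$ & $\SSS^3\cong[5]$ & $x^2+xy+y^2$ & $1/3$\\ \hline
quartic double solid & $\SSS^2\cong[4]$ & $x^2+y^2$ & $1/2$\\ \hline
Gushel--Mukai threefold & $\SSS^2\cong[4]$ & $x^2+y^2$ & $1/2$\\ \hline
Veronese double cone & $\SSS^3\cong[7]$ & $x^2+xy+y^2$ & $2/3$\\ \hline
cubic fivefold & $\SSS^3\cong[7]$ & $x^2+xy+y^2$ & $2/3$\\ \hline
\end{tabular}
\caption{Kuznetsov components of Calabi--Yau dimension $1+2c$}\label{figure}
\end{figure}

\begin{Thm}[Theorem \ref{Thm:Fano}]\label{Thm:FanoA}
Let $X$ be a variety in Figure \ref{figure}.
\begin{enumerate}[\rm(1)]
\item The group $\GL$ acts freely and transitively on $\Stab\Ku(X)$. In particular, $\Stab\Ku(X)$ is biholomorphic to $\C\times\HH$, and every stability condition is Serre-invariant.
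\item $\Ku(X)$ has no non-trivial semiorthogonal decomposition.
\end{enumerate}
\end{Thm}

The study of $\Stab\Ku(X)$ was begun by Pertusi and Yang \cite{PY}. For the first four rows of Figure \ref{figure}, the Serre-invariant stability conditions form one orbit by \cite{FP,JLLZ}, and this orbit is a connected component by Fan, Liu and Ma \cite{FLM}. Those proofs apply Mukai's lemma to the stability condition under study, which must therefore have homological dimension at most two. They give no information on other components. For the last two rows we know of no earlier proof even of uniqueness among the Serre-invariant stability conditions. Part (2) says that the standard decomposition of $\Db(X)$ cannot be refined, not even by a phantom. Such maximal decompositions are the ones that enter Kuznetsov's approach to rationality \cite{Ku2}.

For the other prime Fano threefolds of index two, or of index one and genus at least $6$, the Kuznetsov component is the derived category of a curve of genus at least two or of the $3$-Kronecker quiver \cite{Ku1}. Both have stability manifold $\C\times\HH$ by \cite{Ma,DK}. Thus Theorem \ref{Thm:FanoA} completes the determination of $\Stab\Ku(X)$ in this range, and the answer is always the same.

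Our second application is to surfaces over non-closed fields.

\begin{Thm}[Theorem \ref{Thm:dP}]\label{Thm:dPA}
Let $S$ be a smooth del Pezzo surface of Picard rank one and degree at most $3$ over a field $k$, and let $\Ku(S):=\{E\in\Db(S)\mid\RHom(\OO_S,E)=0\}$. Then both statements of Theorem \ref{Thm:FanoA} hold for $\Ku(S)$.
\end{Thm}

Auel and Bernardara \cite{AB} showed that, in degree at most $4$, this category cannot be decomposed into derived categories of simple algebras, and raised the problem of its indecomposability. Degree $4$ is treated by Elagin \cite{E}, and Theorem \ref{Thm:dPA} settles the remaining degrees.

\subsection{Locating $t$-structures by the Serre functor}\label{section:1.2}
For a finite-dimensional algebra, silting objects correspond to bounded $t$-structures with length hearts \cite{KY}. Iyama and Jin \cite{IJ} refined this in the presence of a Serre functor: if $\X$ is an aisle and $\mathcal Z$ a co-aisle, then a silting object lies in $\X\cap\mathcal Z$ exactly when its heart lies in $\X\cap\SSS\mathcal Z$. They combined this with Serre duality, which leaves only a few degrees for morphisms between objects of such a window.

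Our categories have no silting objects, so their theorem does not apply. In the spirit of the silting correspondence, we use the projective objects of a length heart to rule out length hearts. Then we use the Serre bound on the degrees of morphisms to force every heart into a window $\X\cap\SSS\mathcal Z$. The setting is as follows, and the terms are recalled in Section \ref{Section:pre}.

\begin{Assu}\label{Assu}
$\T$ is an algebraic Ext-finite triangulated category over a field $k$, with a strong generator and a Serre functor $\SSS$, such that the following hold.
\begin{enumerate}
\item[(A1)] The numerical Grothendieck group $\Lambda$ is isomorphic to $\Z^2$, and $\chi(v,v)<0$ for all $0\neq v\in\Lambda$.
\item[(A2)] There is a Serre-invariant stability condition $\sigma_0=(Z_0,\Q)$ such that $\phi(\SSS E)<\phi(E)+3$ for every semistable object $E$, where $\phi$ denotes the phase.
\end{enumerate}
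\end{Assu}

By Proposition \ref{Prop:normal}, we may choose $\sigma_0$ in its orbit so that $\SSS\Q(\phi)=\Q(\phi+1+2c)$ for a constant $0<c<1$. With this choice, our main general result is the following.

\begin{Thm}[Theorem \ref{Thm:window}]\label{Thm:windowA}
Under Assumption \ref{Assu}, every non-trivial torsion pair $\T=\U\perp\V$ is a bounded $t$-structure, and there is $t\in\R$ with
\[\Q_{>t+c}\subset\U\subset\Q_{\ge t}.\]
In particular, its heart is contained in $\Q_{\ge t}\cap\SSS\Q_{<t}$.
\end{Thm}

For an elliptic curve, which may be viewed as the limit $c=0$, the corresponding description of $t$-structures is due to Gorodentsev, Kuleshov and Rudakov \cite{GKR}.

\begin{Cor}[Corollary \ref{Cor:class}]\label{Cor:classA}
Under Assumption \ref{Assu}, the non-trivial torsion pairs of $\T$ are exactly the Happel--Reiten--Smal\o{} tilts of the hearts $\Q[t,t+1)$, $t\in\R$. All semiorthogonal decompositions and all co-$t$-structures of $\T$ are trivial.
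\end{Cor}

Since the window in Theorem \ref{Thm:windowA} has length $c<1$, a central charge determines the position of a heart inside it. This gives the next result.

\begin{Thm}[Theorem \ref{Thm:stab}]\label{Thm:stabA}
Under Assumption \ref{Assu}, $\GL$ acts freely and transitively on $\Stab\T$, and $\Stab\T$ is biholomorphic to $\C\times\HH$.
\end{Thm}

\begin{Ex}
\begin{enumerate}[\rm(1)]
\item Let $X$ be a cubic threefold, so that $c=1/3$. For the heart $\A$ of any bounded $t$-structure on $\Ku(X)$ there is $t$ with
\[\Q(t+\tfrac13,t+1)\subset\A\subset\Q[t,t+\tfrac43].\]
Ideal sheaves of lines are $\sigma_0$-stable by \cite{PY}. Hence they are stable for every stability condition.
\item The sign in (A1) matters. The derived category of the quiver $A_2$ has rank two and satisfies $\SSS^3\cong[1]$, but $\chi$ is positive definite. It has semiorthogonal decompositions and more than one orbit of stability conditions.
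\end{enumerate}
\end{Ex}

\section{Preliminaries}\label{Section:pre}

Let $\T$ be a $k$-linear triangulated category, and put $D:=\Hom_k(-,k)$. Subcategories are full and closed under isomorphisms. We write $\U*\V$ for the subcategory of objects $M$ admitting a triangle $U\to M\to V\to U[1]$ with $U\in\U$ and $V\in\V$. We write $\U^\perp$ and ${}^\perp\U$ for the orthogonals with respect to $\Hom$ in degree zero. An object $E$ is \emph{rigid} if $\Hom(E,E[1])=0$.

We call $\T$ \emph{algebraic} if it is the homotopy category of a pretriangulated dg category, and \emph{Ext-finite} if $\bigoplus_i\Hom(E,F[i])$ is finite-dimensional for all $E,F$. For $G\in\T$, let $\langle G\rangle_1$ consist of the direct summands of finite sums of shifts of $G$, and let $\langle G\rangle_{n+1}$ consist of the direct summands of objects in $\langle G\rangle_n*\langle G\rangle_1$. Then $G$ is a \emph{strong generator} if $\T=\langle G\rangle_n$ for some $n$. A \emph{Serre functor} is an autoequivalence $\SSS$ with functorial isomorphisms $D\Hom(E,F)\cong\Hom(F,\SSS E)$.

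\begin{Def}\label{Def:torsion}
A \emph{torsion pair} $\T=\U\perp\V$ consists of subcategories with $\V=\U^\perp$, $\U={}^\perp\V$ and $\T=\U*\V$. It is \emph{trivial} if $\U=0$ or $\V=0$. It is called
\begin{enumerate}[\rm(1)]
\item a \emph{$t$-structure} if $\U[1]\subset\U$,
\item a \emph{co-$t$-structure} if $\U[-1]\subset\U$,
\item a \emph{semiorthogonal decomposition} if $\U[1]=\U$.
\end{enumerate}
\end{Def}

A $t$-structure has \emph{aisle} $\U$, \emph{co-aisle} $\V$ and \emph{heart} $\A=\U\cap\V[1]$. Its cohomology functors are denoted by $\h^i_\A$. It is \emph{bounded} if $\bigcup_i\U[i]=\T=\bigcup_i\V[i]$.

\begin{Prop}[\cite{HRS,BR}]\label{Prop:HRS}
Let $\U_0$ be the aisle of a bounded $t$-structure with heart $\A_0$. The map
\[\U\mapsto(\X,\Y):=(\U\cap\A_0,\ \U^\perp\cap\A_0)\]
is a bijection from the aisles with $\U_0[1]\subset\U\subset\U_0$ to the torsion pairs of the abelian category $\A_0$. The heart of $\U$ is $\Y[1]*\X$, and is called a \emph{tilt} of $\A_0$.
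\end{Prop}

From now on $\T$ is Ext-finite and has a Serre functor. The \emph{Euler form} is $\chi(E,F):=\sum_i(-1)^i\dim\Hom(E,F[i])$, and the \emph{numerical Grothendieck group} $\Lambda$ is the quotient of $K_0(\T)$ by the kernel of $\chi$. We assume that $\Lambda$ is finitely generated. The following standard argument compares two tilts.

\begin{Lem}\label{Lem:compare}
Let $\U_0,\U_1,\U_2$ be aisles of bounded $t$-structures with $\U_0[1]\subset\U_i\subset\U_0$ for $i=1,2$. Let $N\subset\Lambda_\R$ be a subset with $N\cap(-N)=\emptyset$. If the classes of all non-zero objects in the hearts of $\U_1$ and $\U_2$ lie in $N$, then $\U_1=\U_2$.
\end{Lem}
\begin{proof}
Let $(\X_i,\Y_i)$ be the torsion pairs given by Proposition \ref{Prop:HRS}. Non-zero objects of $\X_1$ have class in $N$ and those of $\Y_2$ have class in $-N$, so $\X_1\cap\Y_2=0$. As $\X_1$ is closed under quotients, $\X_1\subset\X_2$. By symmetry $\X_1=\X_2$.
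\end{proof}

\begin{Def}\label{Def:stab}
A \emph{stability condition} $\sigma=(Z,\PP)$ consists of a homomorphism $Z:\Lambda\to\C$ and additive subcategories $\PP(\phi)$, $\phi\in\R$, with the following properties. The non-zero objects of $\PP(\phi)$ are called \emph{semistable of phase $\phi$}.
\begin{enumerate}[\rm(1)]
\item $\PP(\phi+1)=\PP(\phi)[1]$, and $\Hom(\PP(\phi),\PP(\psi))=0$ for $\phi>\psi$.
\item Every object has a finite filtration by triangles whose factors are semistable of strictly decreasing phases. These are its \emph{HN factors}.
\item $Z(E)\in\R_{>0}e^{i\pi\phi}$ for $0\ne E\in\PP(\phi)$.
\item (Support property) For some norm on $\Lambda_\R$, all semistable $E$ satisfy $\|[E]\|\le|Z(E)|$.
\end{enumerate}
\end{Def}

For an interval $I$, let $\PP(I)$ consist of the objects whose HN factors have phases in $I$. We abbreviate $\PP_{>s}:=\PP(s,\infty)$, and similarly for $\PP_{\ge s}$, $\PP_{<s}$ and $\PP_{\le s}$. Then $\PP_{>s}\perp\PP_{\le s}$ and $\PP_{\ge s}\perp\PP_{<s}$ are bounded $t$-structures with hearts $\PP(s,s+1]$ and $\PP[s,s+1)$. The HN factors of $\h^0_{\PP(s,s+1]}(E)$ are those HN factors of $E$ whose phases lie in $(s,s+1]$.

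A stability condition is determined by $Z$ and its \emph{heart} $\PP(0,1]$. The map $\sigma\mapsto Z$ is a local biholomorphism $\Stab\T\to\Hom(\Lambda,\C)$ \cite{Br,Ba}.

The group $\GL$ consists of the pairs $(T,f)$, where $T\in\mathrm{GL}_2^+(\R)$ acts on $\C=\R^2$ and $f:\R\to\R$ is an increasing bijection with $f(\phi+1)=f(\phi)+1$ and $T(e^{i\pi\phi})\in\R_{>0}e^{i\pi f(\phi)}$. It acts continuously on $\Stab\T$ by $(T,f)(Z,\PP)=(T\circ Z,\PP')$, where $\PP'(f(\phi))=\PP(\phi)$.

\begin{Def}\label{Def:inv}
We call $\sigma=(Z,\PP)$ \emph{Serre-invariant} if there is $(T,f)\in\GL$ with $Z\circ\SSS=T\circ Z$ and $\SSS\PP(\phi)=\PP(f(\phi))$ for all $\phi$.
\end{Def}

Serre-invariance and the inequality in (A2) are preserved by the action of $\GL$. We say that $\sigma$ has \emph{dense phases} if the phases of semistable objects are dense in $\R$. If $\Lambda$ has rank two, this implies that $Z:\Lambda_\R\to\C$ is bijective.

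\begin{Lem}\label{Lem:gap}
If $\sigma=(Z,\PP)$ does not have dense phases, then $\PP(s,s+1]$ is a length category for some $s$.
\end{Lem}
\begin{proof}
Choose $s$ and $0<\epsilon<1$ such that no phase lies in $(s,s+\epsilon)$. Put $\ell:=\re(e^{-i\pi(s+(1+\epsilon)/2)}Z)$. A semistable object $E\in\PP(s,s+1]$ has phase in $[s+\epsilon,s+1]$, so $\ell(E)\ge\sin(\pi\epsilon/2)\,|Z(E)|$. Since $[E]$ is a non-zero lattice vector, the support property bounds $|Z(E)|$ below by a positive constant. Thus the additive function $\ell$ is bounded below by a positive constant on the non-zero objects of $\PP(s,s+1]$.
\end{proof}

\section{Proof of the main theorems}

\subsection{Locating $t$-structures}
This subsection proves the results of Section \ref{section:1.2}, and Assumption \ref{Assu} is in force throughout. Semistability and HN factors refer to $\sigma_0=(Z_0,\Q)$. For $E\in\T$, we write $\Phi(E)$ for the set of phases of its HN factors, and $E_a$ for the factor of phase $a\in\Phi(E)$.

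We begin with the density of phases. For the threefolds in Figure \ref{figure} it also follows from the non-emptiness of moduli spaces \cite{LLPZ}.

\begin{Lem}\label{Lem:dense}
No semistable object is rigid, and $\sigma_0$ has dense phases.
\end{Lem}
\begin{proof}
Let $E$ be semistable. Then $\Hom(E,E[i])=0$ for $i<0$. By (A2), we also have $\Hom(E,E[i])\cong D\Hom(E[i],\SSS E)=0$ for $i\ge3$. Since $Z_0(E)\neq0$, (A1) gives $\chi(E,E)<0$. Hence $\Hom(E,E[1])\ne0$.

Suppose that the phases are not dense. By Lemma \ref{Lem:gap}, some $\B=\Q(s,s+1]$ is a length category. By Proposition \ref{Prop:proj}, there is $0\ne P\in\B$ with $\Hom(P,\B[1])=0$. Take the exact sequence $0\to P''\to P\to P'\to0$ in $\B$, where $P'$ is the HN factor of lowest phase. Both outer terms of the exact sequence
\[\Hom(P'',P')\to\Hom(P',P'[1])\to\Hom(P,P'[1])\]
vanish. So $P'$ is semistable and rigid, a contradiction.
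\end{proof}

\begin{Prop}\label{Prop:normal}
After replacing $\sigma_0$ by a point of its orbit, there are constants $0<c<1$ and $\mu>0$ such that $\SSS\Q(\phi)=\Q(\phi+1+2c)$ for all $\phi$. Moreover, semistable objects $E\in\Q(a)$ and $F\in\Q(b)$ satisfy
\begin{gather}
\Hom(E,F)=0\quad\text{unless}\quad0\le b-a\le1+2c,\label{eq:hom}\\
\chi(E,F)=\mu\,|Z_0(E)|\,|Z_0(F)|\,\sin\pi(b-a-c).\label{eq:chi}
\end{gather}
\end{Prop}
\begin{proof}
By Lemma \ref{Lem:dense}, $Z_0:\Lambda_\R\to\C$ is bijective. By (A1), we may act by $\GL$ so that $|Z_0(v)|^2=-\chi(v,v)$. We identify $\Lambda_\R$ with $\C$ by $Z_0$. The symmetric part of $\chi$ is then $-\re(\bar zw)$, and its antisymmetric part is a multiple of $\im(\bar zw)$. Hence
\[\chi(z,w)=\mu\im(e^{-i\pi c}\,\bar zw)\]
for some $\mu>0$ and $0<c<1$. This is \eqref{eq:chi}.

The identity $\chi(z,w)=\chi(w,\SSS z)$ now gives $\SSS z=e^{i\pi(1+2c)}z$. So the function $f$ in Definition \ref{Def:inv} is $f(\phi)=\phi+g$ for a constant $g\in1+2c+2\Z$. We have $g<3$ by (A2). For semistable $E$ we have $\Hom(E[1],\SSS E)\cong D\Hom(E,E[1])\ne0$ by Lemma \ref{Lem:dense}, so $g\ge1$. Thus $g=1+2c$, and \eqref{eq:hom} follows from Serre duality.
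\end{proof}

We fix this choice of $\sigma_0$. The next inequality is the main step. It belongs to the same family as Mukai's lemma \cite{Mu} and its variants in \cite{HMS,BMMS}, which bound self-extensions in homological dimension at most two. Here the objects $E$ and $F$ are arbitrary, and the dimension $1+2c$ may exceed two.

\begin{Prop}\label{Prop:Mukai}
For all $E,F\in\T$ we have
\[\dim\Hom(E,F)\ \ge\sum_{\substack{a\in\Phi(E),\ b\in\Phi(F)\\ c<b-a<c+1}}\chi(E_a,F_b),\]
and every term on the right is positive.
\end{Prop}
\begin{proof}
The terms are positive by \eqref{eq:chi}. Write $\T=\h^0(\mathcal C)$ for a pretriangulated dg category $\mathcal C$. An iterated cone is represented by a one-sided twisted complex \cite{BK2}. So $E$ is represented by $\bigoplus_aE_a$ with a twisting differential whose components go from $E_a$ to $E_{a'}$ with $a'>a$, and likewise for $F$. Therefore $\Hom(E,F[i])=\h^i(K)$ for a complex $K$ whose underlying graded space is
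\[K=\bigoplus_{a\in\Phi(E),\ b\in\Phi(F)}\mathcal C(E_a,F_b).\]
Its differential is the sum of the differentials of the summands and of terms that strictly increase $b-a$.

For an interval $I$, let $K_I$ be the sum of the summands with $b-a\in I$. It is a subquotient complex of $K$, and it has a finite filtration whose factors are the complexes $\mathcal C(E_a,F_b)$ with $b-a\in I$. By \eqref{eq:hom}, $\h^i(K_I)=0$ whenever $I+i$ does not meet $[0,1+2c]$. Since $c-1<0$ and $c+2>1+2c$, we obtain
\[\h^{-1}(K_{(-\infty,c]})=0,\qquad\h^1(K_{[c+1,\infty)})=0,\qquad\h^i(K_{(c,c+1)})=0\ \text{ for }|i|\ge2.\]
Now consider the short exact sequences of complexes
\begin{gather*}
0\to K_{(c,\infty)}\to K\to K_{(-\infty,c]}\to0,\\
0\to K_{[c+1,\infty)}\to K_{(c,\infty)}\to K_{(c,c+1)}\to0.
\end{gather*}
The first vanishing shows that $\h^0(K_{(c,\infty)})\to\h^0(K)$ is injective. The second shows that $\h^0(K_{(c,\infty)})\to\h^0(K_{(c,c+1)})$ is surjective. By the third, $\dim\h^0(K_{(c,c+1)})$ is at least the Euler characteristic of $K_{(c,c+1)}$, which is the sum in the statement.
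\end{proof}

\begin{Cor}\label{Cor:rigid}
$\T$ has no non-zero rigid object, and no bounded $t$-structure on $\T$ has a length heart. Every stability condition on $\T$ has dense phases.
\end{Cor}
\begin{proof}
Let $E\ne0$ and $a\in\Phi(E)$. Since $c<1<c+1$, the pair $(a,a+1)$ occurs in Proposition \ref{Prop:Mukai} for $F=E[1]$. So $\Hom(E,E[1])\neq0$. The other two claims follow from Proposition \ref{Prop:proj} and Lemma \ref{Lem:gap}.
\end{proof}

We can now prove Theorem \ref{Thm:windowA}, which we restate.

\begin{Thm}[Theorem \ref{Thm:windowA}]\label{Thm:window}
Every non-trivial torsion pair $\T=\U\perp\V$ is a bounded $t$-structure, and there is $t\in\R$ with $\Q_{>t+c}\subset\U\subset\Q_{\ge t}$. Its heart $\A$ satisfies
\begin{equation}\label{eq:heart}
\Q(t+c,t+1)\subset\A\subset\Q[t,t+c+1]\subset\Q_{\ge t}\cap\SSS\Q_{<t}.
\end{equation}
\end{Thm}
\begin{proof}
(a) We first show that $\U[1]\subset\U$, by a standard argument (compare \cite{N}). For $U\in\U$, take a triangle $U'\to U[1]\to V\to U'[1]$ with $U'\in\U$ and $V\in\V$. Then $V[-1]\in U*U'\subset\U$, so $\Hom(V[-1],V)=0$. By Corollary \ref{Cor:rigid}, $V=0$. Hence $\U[1]\subset\U$ and $\V[-1]\subset\V$.

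(b) Let $\Phi(\U)$ be the union of the sets $\Phi(E)$ for $E\in\U$, and define $\Phi(\V)$ in the same way. Let $a\in\Phi(\U)$ and $b\in\Phi(\V)$. Since $\Hom(\U,\V)=0$, Proposition \ref{Prop:Mukai} gives
\begin{equation}\label{eq:forbidden}
b-a\notin(c,c+1).
\end{equation}
We claim that also $b-a\ne c+1$. Suppose that $b=a+c+1$. Applying \eqref{eq:forbidden} to the pairs $(a',b)$ and $(a,b')$, we obtain
\[\Phi(\U)\cap(a,a+1)=\emptyset\quad\text{and}\quad\Phi(\V)\cap(a+c,a+c+1)=\emptyset.\]
By Lemma \ref{Lem:dense}, there is a semistable object $M$ of phase $m$ with $a+c<m<a+1$. Take a triangle $E\to M\to F\to E[1]$ with $E\in\U$ and $F\in\V$. In the heart $\B:=\Q(a+c,a+c+1]$ it gives an exact sequence
\[\h^0_\B(E)\to M\to\h^0_\B(F)\to\h^0_\B(E[1]),\]
where
\[\h^0_\B(E)\in\Q_{\ge a+1},\qquad\h^0_\B(F)\in\Q(a+c+1),\qquad\h^0_\B(E[1])\in\Q_{\le a+1}.\]
The first map vanishes because $m<a+1$, and the last one vanishes because $c>0$. Thus $M\cong\h^0_\B(F)$ has phase $a+c+1$, a contradiction.

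(c) By (a), the set $\Phi(\V)$ is closed under subtracting $1$. So (b) implies that $b-a\le c$ for all $a\in\Phi(\U)$ and $b\in\Phi(\V)$. Both sets are non-empty, so $t:=\inf\Phi(\U)$ is a real number, and
\[\U\subset\Q_{\ge t},\qquad\V\subset\Q_{\le t+c}.\]
Taking orthogonals, we get $\Q_{<t}\subset\V$ and $\Q_{>t+c}\subset\U$. In particular the $t$-structure is bounded. These four inclusions give \eqref{eq:heart}, since $\A=\U\cap\V[1]$ and $\SSS\Q_{<t}=\Q_{<t+1+2c}$.
\end{proof}

\begin{Cor}[Corollary \ref{Cor:classA}]\label{Cor:class}
The non-trivial torsion pairs of $\T$ are exactly the tilts of the hearts $\Q[t,t+1)$, $t\in\R$. All semiorthogonal decompositions and all co-$t$-structures of $\T$ are trivial.
\end{Cor}
\begin{proof}
Since $c<1$, Theorem \ref{Thm:window} gives $\Q_{\ge t}[1]\subset\U\subset\Q_{\ge t}$. So the first claim follows from Proposition \ref{Prop:HRS}. A non-zero subcategory of $\Q_{\ge t}$ is not closed under $[-1]$, which proves the second claim.
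\end{proof}

Next we turn to stability conditions.

\begin{Thm}[Theorem \ref{Thm:stabA}]\label{Thm:stab}
The group $\GL$ acts freely and transitively on $\Stab\T$, and $\Stab\T$ is biholomorphic to $\C\times\HH$.
\end{Thm}
\begin{proof}
Let $\sigma=(Z,\PP)$ be any stability condition. By Corollary \ref{Cor:rigid}, $Z$ is bijective on $\Lambda_\R$. So $Z=T\circ Z_0$ for some $T\in\mathrm{GL}_2(\R)$. For an interval $I$, put $W(I):=\{re^{i\pi\phi}\mid r>0,\ \phi\in I\}$.

(a) Fix $\psi\in\R$. The set $T^{-1}W(\psi,\psi+1]$ is an open half-plane together with one boundary ray. It therefore equals $W(I_\psi)$, where
\[I_\psi=(s_\psi,s_\psi+1]\ \text{ if }\det T>0,\qquad I_\psi=[s_\psi,s_\psi+1)\ \text{ if }\det T<0,\]
and $s_\psi$ is determined modulo $2$. Apply Theorem \ref{Thm:window} to the aisle $\PP_{>\psi}$, and let $t$ be the resulting number. By \eqref{eq:heart}, $Z_0$ sends the non-zero objects of $\Q(t+c,t+1)$ into $W(I_\psi)$. Since $\sigma_0$ has dense phases, we can choose $s_\psi$ so that $[t+c,t+1]\subset[s_\psi,s_\psi+1]$, that is, $t\le s_\psi\le t+c$.

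Now $\PP(\psi,\psi+1]$ and $\Q(I_\psi)$ are two hearts whose aisles lie between $\Q_{\ge t}[1]$ and $\Q_{\ge t}$. The non-zero objects of both have classes in $Z_0^{-1}W(I_\psi)$. By Lemma \ref{Lem:compare},
\begin{equation}\label{eq:equal}
\PP(\psi,\psi+1]=\Q(I_\psi).
\end{equation}

(b) We show that $\det T>0$. The inclusions $\PP_{>0}[1]\subset\PP_{>1/2}\subset\PP_{>0}$, together with \eqref{eq:equal} and the density of phases, give $0\le s_{1/2}-s_0\le1$. By the definition of $s_\psi$, there are $r,r'>0$ such that for all $z\in\C$ we have
\[\im(Tz)=r\im(e^{-i\pi s_0}z),\qquad\re(Tz)=-r'\im(e^{-i\pi s_{1/2}}z).\]
Thus $\det T=rr'\sin\pi(s_{1/2}-s_0)\ge0$. As $T$ is invertible, $\det T>0$.

(c) By (b), $T$ maps $W(s_0,s_0+1]$ onto $W(0,1]$. So it has a lift $(T,f)\in\GL$ with $f(s_0)=0$. The stability condition $(T,f)\sigma_0$ has central charge $Z$ and heart $\Q(s_0,s_0+1]$. It equals $\sigma$ by \eqref{eq:equal}. Hence the action is transitive.

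If $(T,f)$ fixes $\sigma_0$, then $T$ is the identity because $Z_0$ is bijective. Then $f$ is translation by an even integer, which must be $0$. So the action is free. The orbit map $\GL\to\Stab\T$ is a continuous bijection, and it commutes with the local homeomorphisms from both spaces to $\Hom(\Lambda,\C)$. Hence it is a homeomorphism, and $\Stab\T$ is the universal cover of the open set $\mathrm{GL}_2^+(\R)Z_0\subset\Hom(\Lambda,\C)$. This open set is biholomorphic to $\C^\times\times\HH$.
\end{proof}

\begin{Rem}
The bound $3$ in (A2) is what makes $c<1$. This inequality gives all three vanishing statements in the proof of Proposition \ref{Prop:Mukai}. The argument therefore says nothing about Kuznetsov components of Calabi--Yau dimension at least three, such as that of a cubic sevenfold.
\end{Rem}

\subsection{Applications to the varieties of Section \ref{section:1.1}}
Let $\T$ be an admissible subcategory of $\Db(X)$, where $X$ is smooth and projective over $k$. Then $\T$ is algebraic and Ext-finite, and it has a Serre functor \cite{BK1}. The category $\Db(X)$ has a strong generator \cite[Theorem 3.1.4]{BV}, whose projection to $\T$ is a strong generator of $\T$. So only (A1) and (A2) have to be checked.

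\begin{Thm}[Theorem \ref{Thm:FanoA}]\label{Thm:Fano}
Let $X$ be a variety in Figure \ref{figure}. Then $\GL$ acts freely and transitively on $\Stab\Ku(X)\cong\C\times\HH$, and $\Ku(X)$ has no non-trivial semiorthogonal decomposition.
\end{Thm}
\begin{proof}
The Kuznetsov component of a prime Fano threefold of genus $8$ is equivalent to that of a cubic threefold \cite{Ku1}. For the other rows we use three known facts.
\begin{enumerate}[\rm(i)]
\item The Serre functor satisfies the relation $\SSS^q\cong[p]$ displayed in Figure \ref{figure} \cite{Ku3,KP}.
\item The numerical Grothendieck group is $\Z^2$, and in a suitable basis $-\chi(v,v)$ is the form displayed in Figure \ref{figure}. See \cite{Ku1,KP} for the threefolds and \cite{L} for the fivefold.
\item There is a Serre-invariant stability condition. For the threefolds it is constructed in \cite{BLMS}, and its invariance is proved in \cite{PY} for index two and in \cite{PR} for Gushel--Mukai threefolds. For the fivefold it is constructed in the preprint \cite{L}.
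\end{enumerate}
Fact (ii) gives (A1). Let $f$ be the function of Definition \ref{Def:inv} for the stability condition in (iii), and let $\phi$ be the phase of a semistable object. Then $f^q(\phi)=\phi+p$ by (i). If $f(\phi)\ge\phi+3$, then $f^q(\phi)\ge\phi+3q$, which is impossible because $p<3q$. So (A2) holds, and we conclude by Theorem \ref{Thm:stab} and Corollary \ref{Cor:class}.
\end{proof}

In the rest of this subsection, $S$ is a smooth del Pezzo surface over $k$ of Picard rank one and degree $d\le3$. We put $\T:=\Ku(S)$, $\OO:=\OO_S$ and $H:=-K_S$. For $E\in\Db(S)$, let $r(E)$ be its rank and let $e(E):=c_1(E)\cdot H$. The left adjoint $L$ of the inclusion $\T\subset\Db(S)$ is given by the triangle
\begin{equation}\label{eq:L}
\RHom(\OO,E)\otimes\OO\to E\to LE\to\RHom(\OO,E)\otimes\OO[1].
\end{equation}
By Serre duality on $S$, the functor $\Psi:=L(-\otimes\OO(H))$ on $\T$ is isomorphic to $\SSS^{-1}[2]$.

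\begin{Lem}\label{Lem:dPnum}
The category $\T$ satisfies {\rm(A1)}, and $(r,e)$ identifies $\Lambda_\R$ with $\R^2$. In these coordinates, $\Psi(r,e)=(r-e-dr,\ e+dr)$.
\end{Lem}
\begin{proof}
Since the Picard rank is one, $c_1(E)\cdot c_1(F)=e(E)e(F)/d$. Objects of $\T$ satisfy $\chi(\OO,E)=0$. So for $E,F\in\T$, Riemann--Roch gives
\[\chi(E,F)=-r(E)r(F)-e(E)r(F)-e(E)e(F)/d,\qquad\chi(\OO,E(H))=e(E)+dr(E).\]
The form $r^2+re+e^2/d$ is positive definite because $d<4$. The vectors $(r,e)$ of $L\OO_p$, for a closed point $p$, and of $L\OO(H)$ are linearly independent. This proves the first sentence. The formula for $\Psi$ follows from \eqref{eq:L}.
\end{proof}

To verify (A2), we adapt to $S$ the construction of \cite{BLMS} and the invariance argument of \cite{PY}.

\begin{Prop}\label{Prop:dPstab}
The category $\T$ satisfies {\rm(A2)}.
\end{Prop}
\begin{proof}
Define the slope of a sheaf as $e/(dr)$, with torsion sheaves having slope $+\infty$. Let $\D_{>\beta}$ (resp.\ $\D_{\ge\beta}$) consist of the complexes $E\in\Db(S)$ such that $\h^{>0}(E)=0$ and all Harder--Narasimhan slopes of the sheaf $\h^0(E)$ are $>\beta$ (resp.\ $\ge\beta$). By Proposition \ref{Prop:HRS}, these are aisles of bounded $t$-structures.

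(a) Let $\B$ be the heart of $\D_{>-1}$ or of $\D_{\ge0}$. It contains $\OO$ and $\OO(-H)[1]$. By Serre duality, $\Hom(\OO,B[i])=0$ for all $B\in\B$ and $i\ne0,1$. So for $E\in\Db(S)$ we have exact sequences
\[0\to\Hom(\OO,\h^{i-1}_\B(E)[1])\to\Hom(\OO,E[i])\to\Hom(\OO,\h^i_\B(E))\to0.\]
Hence $E\in\T$ if and only if all $\h^i_\B(E)$ lie in $\T$, and both $t$-structures restrict to $\T$. Put $\U:=\D_{>-1}\cap\T$ and $\U':=\D_{\ge0}\cap\T$, with co-aisles $\V,\V'$ and hearts $\A,\A'$. Then $\U[1]\subset\U'\subset\U$.

(b) Put $Z_0:=r+i(e+dr)$, and let $0\ne E\in\A$. The slopes of $\h^0(E)$ are $>-1$ and those of $\h^{-1}(E)$ are $\le-1$, so $\im Z_0(E)\ge0$. If equality holds, then $\h^0(E)$ is zero-dimensional. As $\T$ contains no non-zero zero-dimensional sheaf, we then have $\h^{-1}(E)\ne0$ and $r(E)<0$. So $Z_0$ is a stability function on $\A$.

A subobject $A\subset E$ in $\A$ satisfies $0\le\im Z_0(A)\le\im Z_0(E)$. It also satisfies $r(A)\ge-r(\h^{-1}(E))$, because $\h^{-1}(A)\subset\h^{-1}(E)$. So only finitely many classes of subobjects have $\re Z_0$ below a given bound. This implies the existence of HN filtrations \cite[Section 3]{Ba}. The support property holds because $Z_0$ is bijective on $\Lambda_\R$. By \cite[Proposition 5.3]{Br}, we obtain a stability condition $\sigma_0=(Z_0,\Q)$ with $\Q_{>0}=\U$.

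Let $s\in(0,1)$ be given by $\pi s=\arg(1+id)$. Then $\im(e^{-i\pi s}Z_0)$ is a positive multiple of $e$. Put
\[N_\pm:=\{e>0\}\cup\{e=0,\ \pm r>0\}\subset\Lambda_\R.\]
The non-zero objects of $\Q[s,s+1)$ have classes in $N_+$, and those of $\Q(s,s+1]$ have classes in $N_-$. The non-zero objects of $\A'$ have classes in $N_+$, again because $\T$ contains no non-zero zero-dimensional sheaf. Lemma \ref{Lem:compare} with $\U_0=\U$ gives $\U'=\Q_{\ge s}$.

(c) We show that $\Psi\U\subset\U'$. Let $E\in\U$, so that $E(H)\in\D_{>0}$. For $i\ge2$ we have
\[\Hom(\OO,E(H)[i])\cong D\Hom(E(H),\OO(-H)[2-i])=0.\]
Thus $\RHom(\OO,E(H))\otimes\OO[1]$ is a sum of objects $\OO[j]$ with $j\ge0$. By \eqref{eq:L}, $\Psi E\in\D_{\ge0}$.

(d) We show that $\Psi\V\subset\V'[1]$. Let $F\in\V$. Then $F(H)$ has no cohomology in negative degrees, and $G:=\h^0(F(H))$ is torsion-free with all slopes $\le0$. By \eqref{eq:L}, $\h^i(\Psi F)=0$ for $i<-1$, and $\h^{-1}(\Psi F)$ is the kernel of the evaluation map $\Gamma(G)\otimes\OO\to G$.

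The image $G'$ of this map is globally generated and torsion-free, say of rank $n$. So it contains $\OO^n$ with torsion quotient. Since $e(G')\le0$, the quotient is zero-dimensional. Taking double duals shows that $G'\cong\OO^n$. The map $\Gamma(G)\otimes\OO\to G'$ between trivial bundles is injective on global sections, so it is injective. Hence $\Psi F$ has no cohomology in negative degrees, and $\Psi F\in\V'[1]$.

(e) By (c) and (d), $\U'[1]\subset\Psi\U\subset\U'$. By Lemma \ref{Lem:dPnum} and (b), the non-zero objects of $\Psi\A$ have classes in $N_-$. Lemma \ref{Lem:compare} with $\U_0=\U'=\Q_{\ge s}$ gives
\[\Psi\Q(0,1]=\Q(s,s+1].\]
The map $\Psi$ on $\Lambda_\R$ has determinant $1$, so $Z_0\circ\Psi=T\circ Z_0$ with $T\in\mathrm{GL}^+_2(\R)$. As $T(1)=1+id$, there is a lift $(T,f)$ with $f(0)=s$. The image of $\sigma_0$ under $\Psi$ and the stability condition $(T,f)^{-1}\sigma_0$ both have central charge $T^{-1}\circ Z_0$ and heart $\Q(s,s+1]$. So they coincide, and $\Psi\Q(\phi)=\Q(f(\phi))$ for all $\phi$.

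Since $\SSS\cong\Psi^{-1}[2]$, the stability condition $\sigma_0$ is Serre-invariant, with $\SSS\Q(\phi)=\Q(f^{-1}(\phi)+2)$. For $s-1<\phi\le s$ we have $f^{-1}(\phi)\le0<\phi+1$. By periodicity, $f^{-1}(\phi)+2<\phi+3$ for all $\phi$.
\end{proof}

\begin{Thm}[Theorem \ref{Thm:dPA}]\label{Thm:dP}
Let $S$ be a smooth del Pezzo surface of Picard rank one and degree at most $3$ over a field. Then $\GL$ acts freely and transitively on $\Stab\Ku(S)\cong\C\times\HH$, and $\Ku(S)$ has no non-trivial semiorthogonal decomposition.
\end{Thm}
\begin{proof}
Assumption \ref{Assu} holds by Lemma \ref{Lem:dPnum} and Proposition \ref{Prop:dPstab}. Apply Theorem \ref{Thm:stab} and Corollary \ref{Cor:class}.
\end{proof}

\appendix
\section{Projective objects in length hearts}

Under the correspondence of \cite{KY}, a length heart has a projective generator, namely the zeroth cohomology of its silting object. The following substitute needs no silting object. It combines two standard arguments, and it does not use Assumption \ref{Assu}.

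\begin{Prop}\label{Prop:proj}
Let $\T\neq0$ be an Ext-finite triangulated category with a strong generator. Let $\A$ be the heart of a bounded $t$-structure, and assume that $\A$ is a length category. Then there is $0\ne P\in\A$ with $\Hom(P,\A[1])=0$.
\end{Prop}
\begin{proof}
(a) Let $\T=\langle G\rangle_n$. Let $\Sigma$ be the finite set of composition factors of $\bigoplus_i\h^i_\A(G)$, and let $l$ be the length of this object. Let $\A_j$ consist of the objects of Loewy length at most $j$ whose composition factors lie in $\Sigma$. Each $\A_j$ is closed under subquotients and finite sums, and an extension of objects of $\A_j$ and $\A_{j'}$ lies in $\A_{j+j'}$. By the long exact sequence of cohomology, all cohomology objects of objects in $\langle G\rangle_j$ lie in $\A_{jl}$. Hence $\A=\A_{nl}$.

(b) Put $\kappa:=\sum_{A,B\in\Sigma}\dim\Hom(A,B[1])$, and let $M\in\A$ have simple top. For $j\ge1$ and $B\in\Sigma$, the connecting map
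\[\Hom(\rad^jM/\rad^{j+1}M,B)\to\Hom(M/\rad^jM,B[1])\]
is injective, since every morphism from $M/\rad^{j+1}M$ to $B$ factors through the top. So the length of $\rad^jM/\rad^{j+1}M$ is at most $\kappa$ times the length of $M/\rad^jM$. By (a), $M$ has length at most $(1+\kappa)^{nl}$.

(c) By (b), we can choose $P\in\A$ of maximal length among the objects with simple top. Suppose that $0\to B\to P'\to P\to0$ is a non-split exact sequence with $B$ simple. Every maximal subobject of $P'$ contains $B$, since otherwise it would be a complement of $B$. So $P'$ has simple top and is longer than $P$, a contradiction. Thus $\Hom(P,B[1])=0$ for all simple $B$, and hence $\Hom(P,\A[1])=0$.
\end{proof}

\end{document}
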